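# Hadwiger's theorem on isotropic spaces and the density of smooth valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hadwiger's theorem on every Riemannian isotropic space: each continuous invariant valuation on geodesically convex sets is a smooth valuation. This gives finite classifications in the complex, quaternionic and octonionic projective and hyperbolic spaces. The result follows from a theorem that needs no symmetry: on every complete Riemannian manifold, smooth valuations are dense in continuous ones. We also show that continuous valuations embed canonically in Alesker's generalized valuations.

## 1. Introduction

Throughout, $M$ is a connected complete Riemannian manifold of dimension $n\ge2$. A compact set $K\subset M$ is *convex* if no point of $K$ lies in the cut locus of another and $K$ contains the minimizing segment between any two of its points. In a Hadamard manifold this is the usual notion. In $S^n$ it gives the convex sets contained in an open hemisphere.

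A continuous function $h$ on $K$ is *strongly convex* if, for some $c>0$, the function $h(\gamma(t))-ct^2$ is convex along every unit-speed segment $\gamma$ in $K$. Let $\mathcal K(M)$ consist of the convex sets that are Hausdorff limits of convex sets carrying such a function. The empty set is included as an isolated point. This class contains all sufficiently small convex sets. If $M$ is Hadamard or positively curved, it contains **all** convex sets (Lemma 2.3).

Let $CV(M)$ be the space of Hausdorff-continuous maps $\mu:\mathcal K(M)\to\mathbb R$ with $\mu(\emptyset)=0$ and
$$\mu(K\cup L)+\mu(K\cap L)=\mu(K)+\mu(L)$$
whenever all four sets lie in $\mathcal K(M)$. It contains Alesker's space $\mathcal V^\infty(M)$ of *smooth valuations*
$$\phi(K)=\int_K\varphi+\int_{N(K)}\omega .$$
Here $N(K)$ is the normal cycle in the unit tangent bundle $SM$. The forms $\varphi$ on $M$ and $\omega$ on $SM$ are smooth, and are twisted by the orientation bundle of $M$ if necessary.

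A pair $(M,G)$ is *isotropic* if $G$ is a Lie group of isometries acting transitively on $SM$. By the classification of Wang and Tits, $M$ is then Euclidean or a symmetric space of rank one (see [SW]). These are exactly the geometries in which the invariant smooth valuations form a finite-dimensional space [BFS, §1.2]. They are therefore the natural setting for a theorem of Hadwiger type.

### Previous results

* Hadwiger [Ha] classified the continuous rigid-motion-invariant valuations on $\mathbb R^n$. Alesker [A2, A3, A4] proved finite-dimensionality and smoothness for all flat isotropic spaces. He also proved approximation theorems in $\mathbb R^n$ under rotation or translation invariance [A1, A3].
* The cases $S^2$ and $H^2$ are due to Klain–Rota [KR] and Klain [Kl]. In 2026, Knoerr [K2] and independently Wang–Wu [WW] settled $(S^n,SO(n+1))$, and Lotz [L2] gave another proof. Knoerr [K3] then settled real hyperbolic space. Knoerr's theorems hold already on polytopes, and monotone versions appear in [Fm, L1].
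* In the other curved isotropic spaces, the known classifications assume smoothness. See Bernig–Fu–Solanes [BFS] for complex space forms and Solanes–Wannerer [SW] for the exceptional spheres.

The proofs in constant curvature cut convex sets by totally geodesic hypersurfaces. Rank-one spaces of nonconstant curvature have no such hypersurfaces, and hence no full-dimensional polytopes. To my knowledge, even finite-dimensionality of the continuous invariant valuations was unknown in all of these spaces.

### New results

**Theorem A.** *Let $(M,G)$ be any isotropic space. Every continuous $G$-invariant valuation on the convex subsets of $M$ is the restriction of a unique $G$-invariant smooth valuation.*

By the transfer principle ([F1, §5.3], [SW, §3]), $CV(M)^G$ therefore has the same finite dimension as the space of translation-invariant continuous valuations on $T_oM$ that are invariant under the stabilizer $G_o$. The known smooth classifications now give the following.

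**Corollary.**

1. *On $\mathbb CP^m$ and $\mathbb CH^m$, the continuous valuations invariant under holomorphic isometries form a space of dimension $\binom{m+2}{2}$. They are the polynomials, for the Alesker product, in the first Lipschitz–Killing valuation and the measure of the set of complex hyperplanes meeting $K$ (see [BFS]).*
2. *On $\mathbb OP^2$ and $\mathbb OH^2$, the continuous isometry-invariant valuations form a space of dimension $143$ (see [BV]).*
3. *The classifications of [SW] for $(S^6,G_2)$ and $(S^7,\mathrm{Spin}(7))$ hold for continuous valuations.*

For compact $Z\subset M$ put
$$\|\mu\|_Z=\sup\{|\mu(K)|:K\in\mathcal K(M),\ K\subset Z\}.$$
These seminorms are finite by (5.2), and we use them to topologize $CV(M)$.

**Theorem B.** *For every $M$, the space $\mathcal V^\infty(M)$ is dense in $CV(M)$.*

Alesker's generalized valuations are the elements of $\mathcal V^{-\infty}(M)=\mathcal V_c^\infty(M)^*$, with the weak topology. Smooth valuations embed in this space through the pairing $\int_M\psi\cdot\phi$ [A5].

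**Theorem C.** *The Alesker product extends by continuity to make $CV(M)$ a module over $\mathcal V^\infty(M)$. The embedding of smooth valuations extends uniquely to a continuous injection $CV(M)\to\mathcal V^{-\infty}(M)$. Thus*
$$\mathcal V^\infty(M)\subset CV(M)\subset\mathcal V^{-\infty}(M).$$

### Method

A strictly convex body can be perturbed independently at two separate places, and a valuation is additive under such perturbations. In §3 we show that this additivity, together with continuity under rapid oscillations of the boundary, forces a functional to be a limit of integrals of differential forms. Sections 4 and 5 deduce Theorem B. Sections 6 and 7 deduce Theorems A and C.

Section 3 combines three known ideas: Gaussian smoothing in infinite dimensions [Gr], the Peetre-type description of smooth additive functionals [BDLR], and the oscillation test for null Lagrangians [BCO]. Representation theorems for polynomial local functionals on convex functions appear in [K4]. Here neither polynomiality nor invariance is assumed.

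## 2. Preliminaries

For open $\Omega\subset M$, define $\mathcal K(\Omega)$ and $CV(\Omega)$ using the members of $\mathcal K(M)$ contained in $\Omega$. Write $d_p$ and $d_K$ for distance functions. Inequalities for Hessians are relative to the metric.

Call a ball of radius $R$ *small* if every closed ball of radius at most $4R$ centred at a point $p$ of its closure is convex and satisfies $\operatorname{Hess}d_p^2\ge1$. Every point is the centre of a small ball. The convex subsets of a closed small ball belong to $\mathcal K(M)$ and form a compact space.

A *smooth body* is a convex compact domain inside an open small ball whose boundary is smooth with positive definite second fundamental form.

### 2.1. Convex sets

**Lemma 2.1.** *Let $X$ be an open small ball, or a product of two such balls, and let $D\Subset X$ be open and connected. Suppose no nonconstant segment in $\overline D$ has an interior point on $\partial D$. Then $D$ and $\overline D$ contain the segments between their points.*

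*Proof.* The pairs in $D\times D$ whose segment lies in $D$ form a nonempty open set. The hypothesis makes this set closed, so it is all of $D\times D$. Take limits for $\overline D$. ∎

The hypothesis holds if $\partial D$ is $C^2$ with positive definite second fundamental form. It also holds if $D$ is a strict sublevel set of a function whose Hessian is positive definite on $\partial D$.

The next lemma replaces dissection by hyperplanes.

**Lemma 2.2.** *If $\nu\in CV(\Omega)$ vanishes on the convex subsets of some neighbourhood of each point of $\Omega$, then $\nu=0$.*

*Proof.* By continuity it suffices to treat a set $K$ carrying a strongly convex function $h$. Choose $\delta>0$ so that, for all $p\in K$, the ball $\overline B(p,\delta)$ is convex and $\nu$ vanishes on its convex subsets. Since $d^2$ is smooth near $K\times K$, there is $c>0$ such that $h-c\,d_p^2$ is convex on $K$ for every $p\in K$.

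Put $K_0=K$. If $K_i\neq\emptyset$, let $p_i$ maximize $h$ on $K_i$ and define the convex set
$$K_{i+1}=\{x\in K_i: h(x)-c\,d(p_i,x)^2\le h(p_i)-c\delta^2\}.$$
Then $K_i=K_{i+1}\cup(K_i\cap\overline B(p_i,\delta))$, so $\nu(K_i)=\nu(K_{i+1})$.

By uniform continuity of $h$, the set $K_{i+1}$ misses $B(p_i,\delta')$ for some $\delta'>0$ independent of $i$. The points $p_i$ are thus $\delta'$-separated, so some $K_i$ is empty. Hence $\nu(K)=0$. ∎

**Lemma 2.3.** *If $M$ is Hadamard or has positive sectional curvature, every convex set belongs to $\mathcal K(M)$. In particular, this holds in all isotropic spaces.*

*Proof.* In the Hadamard case use $d_o^2$.

In the positively curved case, $K$ is a topological manifold with possibly empty boundary and totally geodesic interior, and segments between interior points stay in the interior [CG, §1]. Points and segments carry strongly convex functions, so assume $\dim K\ge2$. Since $K$ is compact and contractible, its boundary is nonempty.

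After scaling, $K$ is an Alexandrov space of curvature at least $1$. The function $f=\sin d_{\partial K}$ then satisfies $f''\le-f$ along interior geodesics [Pe, Theorem 3.3.1]. For $t>0$, the set $\{f\ge t\}$ is therefore convex and carries the strongly convex function $-f$. These sets converge to $K$ as $t\to0$. ∎

### 2.2. Smooth valuations

We use the following known results. Write $\mathrm{Val}^\infty=\bigoplus_k\mathrm{Val}_k^\infty$ for the translation-invariant smooth valuations on $\mathbb R^n$, graded by degree. Write $\mathcal K_+^\infty$ for the Euclidean convex bodies with smooth, positively curved boundary.

**(V1)** [A5, AF] Smooth valuations form a sheaf of commutative Fréchet algebras with unit the Euler characteristic $\chi$, natural under diffeomorphisms. There is a filtration
$$\mathcal V^\infty=W_0\supset\dots\supset W_{n+1}=0,\qquad W_iW_j\subset W_{i+j},$$
and $W_1$ consists of the valuations vanishing on points. In a chart $V$, the symbols
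$$\sigma_k\phi(x)(A)=\lim_{t\to0^+}t^{-k}\phi(x+tA)$$
give an isomorphism of graded Fréchet algebras $\bigoplus_k W_k/W_{k+1}\cong C^\infty(V,\mathrm{Val}^\infty)$.

**(V2)** [F2, Theorem 1.2] Let $P\subset\mathbb R^n$ be a compact smooth domain. Let $\kappa$ be a compactly supported smooth measure on the orientation-preserving affine group. Then $\psi_{P,\kappa}=\int\chi(\,\cdot\cap gP)\,d\kappa(g)$ is a smooth valuation, and
$$(\psi_{P,\kappa}\cdot\phi)(K)=\int\phi(K\cap gP)\,d\kappa(g)$$
for all smooth valuations $\phi$ and compact smooth domains $K$.

**(V3)** [BFS, §2.3] If $(M,G)$ is isotropic, then $\dim\mathcal V^\infty(M)^G<\infty$.

**(V4)** [K1] Every element of $\mathrm{Val}^\infty_k$ is a finite linear combination of mixed volumes $V(\,\cdot\,[k],A_1,\dots,A_{n-k})$ with $A_i\in\mathcal K_+^\infty$. This is needed only for Theorem C.

We check that $\mathcal V^\infty(\Omega)$ embeds in $CV(\Omega)$. Suppose $K_j\to K$, and work in the chart $\exp_p^{-1}$ with $p\in K$. A segment $\gamma:[0,1]\to K_j$ from $a$ to $b$ satisfies $|b-a-\dot\gamma(0)|\le C|b-a|^2$. By [Fe, Theorem 4.18], the sets $K_j$ have reach bounded below. Their normal cycles therefore exist, are additive, and converge to $N(K)$ [RZ].

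For injectivity, note that if $A\in\mathcal K_+^\infty$, then $x+tA$ is convex in $M$ for small $t$, by Lemma 2.1. So if $\phi$ vanishes on $\mathcal K(\Omega)$, all its successive symbols vanish, and $\phi=0$.

## 3. Additive functionals on a sphere

Let $S=S^m$ with $m\ge1$, and let $J^lS$ be the bundle of $l$-jets of real functions on $S$. Fix an open set $\mathcal O\subset J^2S$ and put
$$\mathcal D=\{u\in C^2(S):j^2u(S)\subset\mathcal O\}.$$
Call $F:\mathcal D\to\mathbb R$ *additive* if
$$F(u+a+b)+F(u)=F(u+a)+F(u+b)$$
whenever $a,b\ge0$ have disjoint supports and all four functions lie in $\mathcal D$.

**Theorem 3.1.** *Let $F$ be additive, bounded, and uniformly continuous for the supremum norm. Let $\mathcal A\subset C^\infty(S)$ be a nonempty convex set whose $2$-jets lie in a compact subset of $\mathcal O$. For every $\eta>0$ there is a smooth $m$-form $\omega$ on $J^1S$ such that*
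$$\Big|F(u)-\int_S(j^1u)^*\omega\Big|\le\eta\qquad(u\in\mathcal A).$$

*Proof.* **Step 1: smoothing.** For $\delta>0$ consider the convex set
$$\mathcal U=\{u\in C^\infty(S):\operatorname{dist}_{C^2}(u,\mathcal A)<\delta\}.$$
Choose $\delta$ and a neighbourhood $O$ of the identity in $SO(m+1)$ so that
$$u\circ g+z\in\mathcal D,\qquad |F(u\circ g+z)-F(u)|\le\eta$$
for all $u\in\mathcal U$, $g\in O$ and $\|z\|_{C^2}\le\delta$. This is possible by compactness of the jets and the uniform Lipschitz bound on $\mathcal U$. Extend $F$ by zero outside $\mathcal D$.

Choose Sobolev spaces $H=H^s\subset H^{s_0}\subset C^2(S)$ with the first inclusion Hilbert–Schmidt. Let $\gamma$ be the centred Gaussian measure on $H^{s_0}$ with Cameron–Martin space $H$. Let $w\ge0$ be a smooth compactly supported function of $\|z\|^2_{H^{s_0}}$, supported in $\{\|z\|_{C^2}\le\delta\}$, with $\int w\,d\gamma=1$. Put
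$$F_1(u)=\int F(u+z)\,w(z)\,d\gamma(z).$$
The Cameron–Martin formula [Bo, §2.4] gives, for $h\in H$,
$$F_1(u+h)=\int F(u+z)\,\Gamma(h)(z)\,d\gamma(z),\qquad \Gamma(h)(z)=w(z-h)\,e^{\hat h(z)-\|h\|_H^2/2},$$
where $\hat h$ is the Gaussian linear functional associated with $h$. The first factor of $\Gamma$ is smooth from $H$ to $L^\infty(\gamma)$, and the second is smooth from $H$ to $L^2(\gamma)$. Hence $F_1$ is Fréchet smooth on $H$, with
$$D^kF_1(u)[a_1,\dots,a_k]=\int F(u+z)\,D^k\Gamma(0)[a_1,\dots,a_k](z)\,d\gamma(z).\tag{3.1}$$
Each derivative is bounded uniformly in $u$, and the weight in (3.1) vanishes off $\operatorname{supp}w$.

Let $\rho$ be a smooth probability density supported in $O$, and define
$$\overline F(u)=\int F_1(u\circ g)\,\rho(g)\,dg .$$
This functional is smooth on $H$, and $|\overline F-F|\le\eta$ on $\mathcal U$. It has two further properties.

* **(a)** For $k\ge0$ and fixed smooth $a_i$, the map $u\mapsto D^k\overline F(u)[a_1,\dots,a_k]$ is continuous on $\mathcal U$ for the supremum norm.
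* **(b)** $D^2\overline F(u)[a,b]=0$ if $u\in\mathcal U$ and $a,b$ are smooth with disjoint supports.

Property (a) follows from (3.1). For $a,b\ge0$, property (b) follows by differentiating the additivity identity, which $\overline F$ inherits. In general, write $a$ and $b$ as differences of nonnegative smooth functions supported in disjoint neighbourhoods of their supports.

We will show that $\overline F$ is exactly the integral of a form.

**Step 2: the first variation is a differential operator.** Put $E(u)=D\overline F(u)\in H^{-s}$. For $X\in\mathfrak{so}(m+1)$, viewed as a vector field on $S$,
$$(Xa)\circ g=\frac{d}{dt}\Big|_{t=0}a\circ(e^{tX}g).$$
The Laplacian of $S$ is a sum of squares of such fields. Integration by parts in $g$ therefore writes $\langle E(u),(1-\Delta)^ka\rangle$ as a finite sum of terms
$$\int \tilde\rho(g)\,D^{j+1}F_1(u\circ g)\big[(P_1u)\circ g,\dots,(P_ju)\circ g,\ a\circ g\big]\,dg,$$
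where $\tilde\rho$ is smooth and the $P_i$ are linear differential operators of order at most $2k$.

Thus $E:H^{s+2k}\to H^{2k-s}$ is smooth for every $k$. In particular, $E$ takes smooth finite-dimensional families of smooth functions to smooth families of smooth functions. It is also continuous from $C^r$ to $C^0$ for some $r\ge2$.

If $u,v\in\mathcal U$ agree near $x$, then (b) gives
$$\langle E(v)-E(u),a\rangle=\int_0^1D^2\overline F(u+t(v-u))[v-u,a]\,dt=0$$
for all $a$ supported near $x$. Hence $E(u)(x)=E(v)(x)$.

Suppose only that $j^r_xu=j_x^rv$. Let $\zeta_\tau$ be a cutoff at scale $\tau$ that equals $1$ near $x$. Then $v+\zeta_\tau(u-v)$ agrees with $u$ near $x$ and tends to $v$ in $C^r$ as $\tau\to0$. So again $E(u)(x)=E(v)(x)$.

Let $\mathcal J^l\subset J^lS$ be the set of $l$-jets of members of $\mathcal U$. It is open and has convex fibres over $S$. We have shown that
$$D\overline F(u)[a]=\int_S a\,e(j^ru)\qquad(u\in\mathcal U)\tag{3.2}$$
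for a function $e$ on $\mathcal J^r$. This function is smooth. Indeed, the families $u+\zeta P$, with $\zeta$ a cutoff and $P$ a small polynomial of degree at most $r$ in a chart, locally parametrize $\mathcal J^r$.

**Step 3: $e$ is polynomial in the derivatives of order at least two.** Work in a chart, and absorb the volume density into $e$. Let $u_\alpha$ be the jet coordinates and $\partial_\alpha=\partial/\partial u_\alpha$. Call a smooth function $p$ on $\mathcal J^r$ *weakly continuous* if $p(j^ru_i)\to p(j^ru)$ as distributions whenever $u_i\to u$ uniformly within $\mathcal U$.

Every derivative $\partial_{\alpha_1}\cdots\partial_{\alpha_k}e$ is weakly continuous. To see this, differentiate (3.2):
$$D^{k+1}\overline F(u)[a,a_1,\dots,a_k]=\int a\sum_{\alpha_1,\dots,\alpha_k}(\partial_{\alpha_1}\cdots\partial_{\alpha_k}e)(j^ru)\prod_iD^{\alpha_i}a_i\,dx .$$
Take the $a_i$ to be monomials near $\operatorname{supp}a$ and apply (a). The matrix $(D^\alpha x^\beta)_{|\alpha|,|\beta|\le r}$ is triangular with a smooth inverse, so we can solve for each coefficient.

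For $\xi\in\mathbb R^m\setminus\{0\}$ put $Y_{l,\xi}=\sum_{|\alpha|=l}\xi^\alpha\partial_\alpha$. We claim:
$$\text{if $p$ is weakly continuous and depends only on the $l$-jet, with $l\ge2$, then }Y_{l,\xi}^2\,p=0.\tag{3.3}$$
Fix $u\in\mathcal U$ and a cutoff $\zeta$. For small $|t|$, the functions $u+t\lambda^{-l}\zeta\cos(\lambda\xi\cdot x)$ lie in $\mathcal U$ for all $\lambda\ge1$, and they tend uniformly to $u$ as $\lambda\to\infty$. Taking the weak limit gives
$$p(j^l_xu)=\frac1{2\pi}\int_0^{2\pi}p\big(j_x^lu+t\zeta(x)\cos\theta\;Y_{l,\xi}\big)\,d\theta .$$
Two derivatives at $t=0$ prove (3.3).

Next we show, by descending induction on $l=r,\dots,2$, that some power of each $\partial_\alpha$ with $|\alpha|=l$ kills $e$. Call $\partial_\alpha$ *higher* if $|\alpha|>l$. By the induction hypothesis there is $N$ such that every product of $N$ higher derivatives kills $e$. For $l=r$ take $N=1$.

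Write $Y=Y_{l,\xi}$, and suppose that $Y^{2i}\Pi e=0$ for all products $\Pi$ of $N-i$ higher derivatives. If $\Pi'$ is a product of $N-i-1$ of them, then $Y^{2i}\Pi'e$ depends only on the $l$-jet. By (3.3), $Y^{2i+2}\Pi'e=0$. After $N$ steps we obtain $Y^{2N}e=0$. The operators $Y_{l,\xi}$ commute and span the same space as the $\partial_\alpha$ with $|\alpha|=l$. This completes the induction.

Consequently $e$ is a polynomial, of some degree $d$, in the variables $u_\alpha$ with $|\alpha|\ge2$. Its coefficients are smooth functions on $\mathcal J^1$.

**Step 4: $e$ has order at most two.** Fix $u\in\mathcal U$ and put
$$a_\lambda=\lambda^{-2}\zeta\cos(\lambda\xi\cdot x),\qquad f_\lambda(t)=\overline F(u+ta_\lambda)-\overline F(u).$$
There is $\tau>0$ such that $u+ta_\lambda\in\mathcal U$ for all $|t|\le\tau$ and $\lambda\ge1$. By (a), $f_\lambda\to0$ uniformly on $[-\tau,\tau]$. Moreover,
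$$f_\lambda^{(k+1)}(t)=\int a_\lambda\,\frac{d^k}{dt^k}\,e\big(j^r(u+ta_\lambda)\big)\,dx .$$
At most $d$ of the $k$ derivatives can fall on the monomials in $e$, which contribute $O(\lambda^{rd})$. Every other derivative falls on a coefficient and contributes a factor $O(\|a_\lambda\|_{C^1})=O(\lambda^{-1})$. Hence $f_\lambda^{(k+1)}=O(\lambda^{rd+d-k})$, which tends to zero for large $k$. The interpolation inequality
$$|f''(0)|\le C\big(\sup|f|+\sup|f^{(k+1)}|\big)$$
now gives $f_\lambda''(0)\to0$.

On the other hand,
$$f_\lambda''(0)=\int a_\lambda\,La_\lambda\,dx,\qquad L=\sum_\alpha(\partial_\alpha e)(j^ru)\,D^\alpha .$$
The real operator $L$ is formally symmetric because $D^2\overline F(u)$ is symmetric. If $L\ne0$, its order $l$ is therefore even. With $\sigma_L$ its principal symbol,
$$f_\lambda''(0)=\pm\tfrac12\lambda^{l-4}\Big(\int\zeta^2\sigma_L(x,\xi)\,dx+o(1)\Big).$$
We can choose $\zeta$ and $\xi$ so that the integral is nonzero. This forces $l<4$, and so $l\le2$. Since $u$ was arbitrary, $e$ depends only on the $2$-jet. By (3.3), $Y_{2,\xi}^2e=0$ for all $\xi$.

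**Step 5: construction of the form.** We use a classical fact: a polynomial on symmetric $m\times m$ matrices that is affine in every direction $\xi\xi^T$ is a linear combination of minors, including the constant $1$.

Here is a proof. The directions $\xi\xi^T$ span the symmetric matrices, so these polynomials form a finite-dimensional $GL_m$-module under congruence. A generic symmetric matrix is congruent, by a unipotent triangular matrix, to $\operatorname{diag}(\Delta_1,\Delta_2/\Delta_1,\dots)$, where the $\Delta_i$ are its leading principal minors. A highest weight vector restricts to a monomial on diagonal matrices. Its exponents are nonincreasing by dominance, and they lie in $\{0,1\}$ by hypothesis. The vector is therefore a multiple of $1$ or of some $\Delta_i$. The Cauchy–Binet formula completes the proof.

Fix $u_0\in\mathcal A$. By (3.2),
$$\overline F(u)=\overline F(u_0)+\int_S\ell(j^2u),\qquad \ell(j^2u)=(u-u_0)\int_0^1e\big(j^2(u_0+t(u-u_0))\big)\,dt .$$
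In a chart, $\ell$ is polynomial in $D^2u$ and affine in rank-one directions. It is thus a combination of minors of $D^2u$ with smooth coefficients on $\mathcal J^1$.

In coordinates $(x,u,p)$ on $J^1S$, each minor times $dx$ is the pullback under $j^1u$ of some $\pm dx_I\wedge dp_J$. A partition of unity on $S$ now gives a smooth $m$-form on $\mathcal J^1$ representing $\overline F$. The constant $\overline F(u_0)$ is represented by a multiple of the volume form of $S$. Finally, the $1$-jets of $\mathcal A$ lie in a compact subset of $\mathcal J^1$, so a cutoff gives the required form on $J^1S$. ∎

## 4. Local approximation

Theorem 3.1 applies to families of bodies whose curvatures are bounded above and away from zero. We construct an operation that produces such bodies and respects unions and intersections.

Fix a small ball $B=B(o,R)$. Let $x,y\in B$, $X\in T_xM$ and $Y\in T_yM$. Let $\gamma:[0,1]\to B$ be the segment from $x$ to $y$, let $\Pi$ be parallel transport along it, and let $J$ be the Jacobi field with end values $X,Y$. The second variation formula expresses the Hessian of $d^2$ on $B\times B$ as the quadratic form
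$$\operatorname{Hess}(d^2)(X,Y)=2\int_0^1\big(|J'|^2-\langle \mathrm{Rm}(J,\dot\gamma)\dot\gamma,J\rangle\big)\,dt .$$
We have $|J|^2\le2|Y|^2+2\int|J'|^2$ and $\int|J'|^2\ge|Y-\Pi X|^2$. After shrinking $R$, it follows that
$$\operatorname{Hess}(d^2)(X,Y)\ge|Y-\Pi X|^2-C_0\,d(x,y)^2|Y|^2 .$$

Choose $r>0$ with $4r<R$ and $r^{-2}\ge4C_0+1$. For $0<\varepsilon\le r$ put
$$c(x,y)=\varepsilon^{-2}d(x,y)^2+r^{-2}d(o,y)^2 .$$
The set $\{c\le4\}$ is compact in $B\times B$, and on it
$$\operatorname{Hess}c\,(X,Y)\ge\varepsilon^{-2}|Y-\Pi X|^2+|Y|^2 .\tag{4.1}$$
The set $\{c<4\}$ is connected: move $x$ to $y$, and then both to $o$. By Lemma 2.1 it contains the segments between its points.

Let $U=B(o,r/2)$. For nonempty $K\in\mathcal K(U)$ define
$$f_K(y)=\min_{x\in K}c(x,y),\qquad K^\varepsilon=\{f_K\le1\},$$
and put $\emptyset^\varepsilon=\emptyset$.

Given $y_0,y_1\in\{f_K<4\}$ with nearest points $x_0,x_1\in K$, apply (4.1) along the segment from $(x_0,y_0)$ to $(x_1,y_1)$. This gives
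$$f_K(y_t)\le(1-t)f_K(y_0)+tf_K(y_1)-\tfrac12t(1-t)\,d(y_0,y_1)^2 .\tag{4.2}$$
Thus $K^\varepsilon$ is convex. It contains $K$, because $f_K\le1/4$ on $K$, and it lies within distance $\varepsilon$ of $K$.

**Lemma 4.1.**

1. *For $\mu\in CV(M)$, the formula $\mu^\varepsilon(K)=\mu(K^\varepsilon)$ defines an element of $CV(U)$, and $\mu^\varepsilon\to\mu$ uniformly on $\mathcal K(U)$ as $\varepsilon\to0$.*
2. *Every nonempty $K\in\mathcal K(U)$ is a limit of smooth bodies.*

*Proof.* (1) Suppose $K$ and $L$ are nonempty and $K\cup L$ is convex. For $y\in B$, the segment joining the nearest points to $y$ in $K$ and in $L$ meets $K\cap L$. Convexity of balls gives $d_{K\cap L}=\max(d_K,d_L)$ on $B$. Also $d_{K\cup L}=\min(d_K,d_L)$. Hence
$$(K\cap L)^\varepsilon=K^\varepsilon\cap L^\varepsilon,\qquad (K\cup L)^\varepsilon=K^\varepsilon\cup L^\varepsilon .$$
The convex function $f_K$ depends continuously on $K$ and has minimum less than $1$, so $K^\varepsilon$ depends continuously on $K$. Uniform convergence follows from uniform continuity of $\mu$ on the convex subsets of $\overline B$.

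(2) By (4.2) and the Greene–Wu smoothing theorem [GW], $f_K$ is a uniform limit on $\{f_K\le3\}$ of smooth functions $f$ with positive definite Hessian. For a close approximation, the sublevel set $\{f\le1\}$ in that domain is a smooth body. It contains $K$ and lies within $2\varepsilon$ of $K$. Let $\varepsilon\to0$. ∎

Together with Lemma 2.2, part (2) gives a uniqueness principle.

**Corollary 4.2.** *If $\nu\in CV(\Omega)$ vanishes on the smooth bodies in some neighbourhood of each point of $\Omega$, then $\nu=0$.*

Call $\nu\in CV(\Omega)$ *locally approximable* if each point of $\Omega$ has a neighbourhood $V$ such that $\nu$ is a uniform limit on $\mathcal K(V)$ of elements of $\mathcal V^\infty(V)$.

**Proposition 4.3.** *The valuation $\mu^\varepsilon\in CV(U)$ is locally approximable.*

*Proof.* Fix $\varepsilon$ and $p\in U$. Let $S$ be the unit sphere of $T_pM$. For $u\in C^2(S)$ with $0<u<3r$, put
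$$K_u=\{\exp_p(t\theta):\theta\in S,\ 0\le t\le u(\theta)\}\subset B.$$
Computing with the defining function $t-u(\theta)$ shows that the second fundamental form of $\partial K_u$ is a positive multiple of $Q(j^1u)-\nabla^2u$. Both the multiple and the symmetric form $Q$ depend smoothly on the $1$-jet.

Let $\mathcal O$ be the set of $2$-jets with $0<u<3r$ and $\nabla^2u<Q(j^1u)$, and define $\mathcal D$ as in §3. For $u\in\mathcal D$, the set $K_u$ is convex by Lemma 2.1. The functional $F(u)=\mu(K_u)$ is bounded and uniformly continuous for the supremum norm. It is additive because, for $a,b\ge0$ with disjoint supports,
$$K_{u+a}\cup K_{u+b}=K_{u+a+b},\qquad K_{u+a}\cap K_{u+b}=K_u .$$

*Uniform bounds.* Let $V=B(p,\delta)\subset U$ with $\delta\le\varepsilon/2$. For nonempty $K\in\mathcal K(V)$ we have $f_K(p)\le1/2$. Hence $K^\varepsilon$ has a radial function $u_K$ about $p$, with $0<u_K\le2\varepsilon$. The function $u_{\{x\}}(\theta)$ is smooth in $(x,\theta)\in V\times S$. Put $u_0=u_{\{p\}}$.

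Now let $K\subset V$ be a smooth body. For $y\in B\setminus K$, the nearest point $x\in K$ is a nondegenerate minimum of $d_y^2$ on $\partial K$. It therefore depends smoothly on $y$, and $f_K$ is smooth off $K$.

We have $f_K\le c(x,\cdot)$, with equality at $y$. Together with (4.2), this gives
$$|df_K|\le C,\qquad 1\le\operatorname{Hess}f_K\le C\qquad\text{on }\partial K^\varepsilon .$$
By convexity, the radial derivative of $f_K$ on $\partial K^\varepsilon$ is at least $1/(4\varepsilon)$. The functions $u_K$ are bounded below because the $f_K$ are uniformly Lipschitz. Implicit differentiation now gives constants $C_1,\beta>0$, independent of $K$ and $\delta$, with
$$\|u_K\|_{C^2}\le C_1,\qquad \nabla^2u_K\le Q(j^1u_K)-3\beta .$$

Choose $\tau>0$ so that $\|u-u_0\|_{C^1}\le\tau$ implies $|Q(j^1u)-Q(j^1u_0)|\le\beta$ and confines the values of $u$ to a compact subinterval of $(0,3r)$. The set
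$$\mathcal A=\{u\in C^\infty(S):\ \|u-u_0\|_{C^1}\le\tau,\ \ \|u\|_{C^2}\le C_1,\ \ \nabla^2u\le Q(j^1u_0)-2\beta\}$$
is convex, and its $2$-jets lie in a compact subset of $\mathcal O$.

As $\delta\to0$, we have $u_K\to u_0$ uniformly, and hence in $C^1$ by the $C^2$ bound. Fix $\delta$ so small that $u_K\in\mathcal A$ for every smooth body $K\subset V$. For each $\eta>0$, Theorem 3.1 provides a form $\omega$ such that, for all these bodies,
$$\Big|\mu^\varepsilon(K)-\int_S(j^1u_K)^*\omega\Big|\le\eta .\tag{4.3}$$

*Transfer to the normal cycle.* For $(x,v)\in SV$, let $y$ be the point where the ray $\exp_x(tv)$ leaves $\{x\}^\varepsilon$. Let $\theta\in S$ be the direction of $y$ from $p$, and put
$$\Theta(x,v)=j^1_\theta u_{\{x\}} .$$
The ray crosses the boundary transversally, so $\Theta:SV\to J^1S$ is smooth.

If $(x,v)\in N(K)$, then $x$ minimizes the convex function $d_y^2$ on $K$. Thus $u_{\{x\}}\le u_K$ with equality at $\theta$, and so $\Theta(x,v)=j_\theta^1u_K$. Normal projection and radial projection give orientation-preserving diffeomorphisms $N(K)\to\partial K^\varepsilon\to S$. Therefore
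$$\int_S(j^1u_K)^*\omega=\int_{N(K)}\Theta^*\omega .$$
The right side is a smooth valuation on $V$. By (4.3), Lemma 4.1(2) and continuity, it is within $\eta$ of $\mu^\varepsilon$ on all of $\mathcal K(V)$. ∎

## 5. Proof of Theorem B

Identify a chart of $M$ with $\mathbb R^n$. Take $P$ and $\kappa$ as in (V2), such that $gP$ is a smooth body of $M$ for every $g\in\operatorname{supp}\kappa$. Let $Y$ be the compact union of these bodies. For a continuous valuation $\nu$ defined near $Y$, define the *cut operator*
$$T\nu(K)=\int\nu(K\cap gP)\,d\kappa(g),\qquad K\in\mathcal K(M).$$

**Lemma 5.1.** *We have $T\nu\in CV(M)$, and*
$$\|T\nu\|_Z\le\|\kappa\|_{L^1}\|\nu\|_{Z\cap Y}.$$
*If $\phi$ is smooth, then $T\phi=\psi_{P,\kappa}\cdot\phi$, which is a smooth valuation supported in $Y$.*

*Proof.* Fix $K$. We first show that the set of $g$ for which $K$ meets $gP$ but not its interior is null. Fix the linear part $L$ of $g$. Any such translation part lies on the boundary of $k-LP$ for some $k\in K$, and the interior of $k-LP$ contains no such translation part. The exceptional set therefore has no Lebesgue density points, so it is null.

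For every other $g$, the set $K\cap\operatorname{int}gP$ is dense in $K\cap gP$. Hence $K_j\to K$ implies $K_j\cap gP\to K\cap gP$; compare [WW, §5.2]. The same argument shows that the integrand is continuous at these $g$. Dominated convergence gives continuity of $T\nu$. The valuation property and the bound are immediate.

For smooth $\phi$, the valuations $T\phi$ and $\psi_{P,\kappa}\cdot\phi$ agree on smooth bodies in the chart by (V2), and both vanish away from $Y$. Corollary 4.2 shows that they are equal. ∎

Let $Z\subset\Omega$ be compact. Around each point of $Z$ we can choose an arbitrarily small closed ball $Z_i\subset\Omega$ and a cut operator $T_i$ with two properties: its measure is a probability measure, and its bodies lie in $\operatorname{int}Z_i$ and contain a common neighbourhood $V_i$ of the point. Take finitely many, so that $V_1,\dots,V_N$ cover $Z$.

For any valuation $\nu'$, the valuation $(1-T_i)\nu'$ vanishes on $\mathcal K(V_i)$. Every $T_j$ preserves this property. By Lemma 2.2, $(1-T_1)\cdots(1-T_N)\nu$ vanishes on $\mathcal K(\bigcup_i V_i)$ for every $\nu\in CV(\Omega)$. Equivalently,
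$$\nu=\sum_{i=1}^N(1-T_1)\cdots(1-T_{i-1})\,T_i\nu\qquad\text{on }\mathcal K\Big(\bigcup_iV_i\Big).\tag{5.1}$$
In particular,
$$\|\nu\|_Z\le2^N\max_i\|\nu\|_{Z_i}<\infty .\tag{5.2}$$

**Lemma 5.2.** *If $\nu\in CV(\Omega)$ is locally approximable and $Z\subset\Omega$ is compact, then $\nu$ is a $\|\cdot\|_Z$-limit of elements of $\mathcal V^\infty(M)$.*

*Proof.* Choose the balls $Z_i$ inside neighbourhoods on which $\nu$ is approximable. Given $\eta>0$, take smooth valuations $\phi_i$ near $Z_i$ with $\|\nu-\phi_i\|_{Z_i}\le\eta$. Replace $T_i\nu$ by $T_i\phi_i$ in (5.1). By Lemma 5.1 the result is a smooth valuation on $M$, and its $\|\cdot\|_Z$-distance from $\nu$ is at most $2^N\eta$. ∎

*Proof of Theorem B.* Let $\mu\in CV(M)$ and $o\in M$, and use the notation of §4. By Proposition 4.3 and Lemma 5.2, each $\mu^\varepsilon$ is a uniform limit of smooth valuations on the convex subsets of $\overline B(o,r/4)$. By Lemma 4.1(1), so is $\mu$. Thus $\mu$ is locally approximable, and a second application of Lemma 5.2 proves the theorem. ∎

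## 6. Proof of Theorem A

When $G$ is noncompact, approximants cannot simply be averaged over $G$. We instead average intersections with a moving body, as in Hadwiger's proof of the kinematic formula, and show that the resulting operator is invertible.

**Proposition 6.1.** *Let $G$ be a closed group of isometries acting transitively on $M$. Then $\mathcal V^\infty(M)^G$ is dense in $CV(M)^G$.*

*Proof.* Write $(g\nu)(K)=\nu(g^{-1}K)$. Fix a cut operator $T$ defined by a probability measure, and let $\psi=\psi_{P,\kappa}$. Using a left Haar measure on $G$, put
$$\overline T\nu=\int_G gTg^{-1}\nu\,dg,\qquad \overline\psi=\int_Gg\psi\,dg .$$
The action is proper, so only a compact set of elements $g$ contributes on each compact subset of $M$. Thus $\overline T$ is a continuous operator on $CV(M)$, and $\overline\psi\in\mathcal V^\infty(M)^G$. On smooth valuations, $\overline T$ is multiplication by $\overline\psi$.

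By transitivity, $\overline\psi(\{x\})$ is a positive constant. Normalize the Haar measure so that this constant is $1$. Then $\chi-\overline\psi\in W_1$, and (V1) gives $(1-\overline T)^{n+1}=0$ on $\mathcal V^\infty(M)$. By Theorem B the same identity holds on $CV(M)$. Hence
$$\mu=\sum_{k=0}^n(1-\overline T)^k\,\overline T\mu\qquad(\mu\in CV(M)).\tag{6.1}$$

Let $\mathcal I$ be the closure of $\mathcal V^\infty(M)^G$ in $CV(M)$. It is stable under $\overline T$. Suppose $\mu$ is invariant, and choose smooth valuations $\phi_j\to\mu$. Then
$$\overline T\mu=\int_Gg(T\mu)\,dg=\lim_{j\to\infty}\int_Gg(T\phi_j)\,dg .$$
Each $T\phi_j$ is smooth and compactly supported, so each integral on the right is a smooth invariant valuation. Hence $\overline T\mu\in\mathcal I$, and (6.1) gives $\mu\in\mathcal I$. ∎

*Proof of Theorem A.* Replacing $G$ by its closure does not change the invariant valuations. By Lemma 2.3, $\mathcal K(M)$ consists of all convex sets. By (V3), the space $\mathcal V^\infty(M)^G$ is finite-dimensional, and hence closed in $CV(M)$. Proposition 6.1 therefore gives $CV(M)^G=\mathcal V^\infty(M)^G$. Uniqueness was shown in §2.2. ∎

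## 7. Proof of Theorem C

In this section valuations may take complex values. Let $Z$ be a closed small ball in a chart identified with $\mathbb R^n$. For $\psi\in\mathcal V^\infty(\mathbb R^n)$ put
$$q(\psi)=\sup\{\|\psi\cdot\phi\|_Z:\ \phi\in\mathcal V^\infty(\mathbb R^n),\ \|\phi\|_Z\le1\}\in[0,\infty].$$
Here $\|\cdot\|_Z$ still refers to sets that are convex in $M$.

The function $q$ is a lower semicontinuous extended seminorm. It is submultiplicative where it is finite, and it depends only on $\psi$ near $Z$. By Baire's theorem, it is continuous on any closed subspace on which it is finite.

**Lemma 7.1.** *The seminorm $q$ is finite, and hence continuous.*

*Proof.* For $A\in\mathcal K_+^\infty$ and $\rho\in C^\infty(\mathbb R^n)$, let $\psi_{A}^{\rho}$ be the smooth valuation that equals $\int_{K-A}\rho\,dx$ on Euclidean convex sets $K$. It is represented by the forms
$$\rho\,dx\quad\text{and}\quad\int_0^1\iota_{\partial_t}\Phi^*(\rho\,dx)\,dt,\qquad \Phi(t,x,v)=x+t\nabla h_{-A}(v),\tag{7.1}$$
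where $h_{-A}$ is the support function.

Let $Z'$ be the closed Euclidean $2$-neighbourhood of $Z$. Suppose $A$ lies in the unit ball and its principal curvatures exceed a sufficiently large constant. Then all $A+x$ with $x\in Z'$ are smooth bodies of $M$. We claim that
$$q(\psi_A^\rho)\le\int_{Z'}|\rho| .\tag{7.2}$$
After multiplying $\rho$ by a cutoff equal to $1$ near $Z-A$, we may assume $\operatorname{supp}\rho\subset Z'$. Let $\kappa_j$ be the product of $\rho\,dx$ with an approximate identity on $GL_n^+$. By (7.1), $\psi_{A,\kappa_j}\to\psi_A^\rho$. Lemma 5.1 and lower semicontinuity give (7.2).

Now take $\rho=1$ and $-A=\sum t_iA_i$, with $A_i\in\mathcal K_+^\infty$ and small $t_i>0$. The mixed volumes in (V4) are linear combinations of the resulting valuations. Thus $q$ is finite, and hence continuous, on $\mathrm{Val}^\infty$.

For $\xi\in\mathbb R^n$, let $A_\xi$ be the ball about $0$ of radius $r_0/(1+|\xi|)$, with $r_0\le1$ small and fixed. Put
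$$\psi_\xi=\Big(\int_{A_\xi}e^{i\xi\cdot x}dx\Big)^{-1}\psi_{A_\xi}^{\rho_\xi},\qquad \rho_\xi(x)=e^{i\xi\cdot x}.$$
Then $\psi_\xi(\{x\})=e^{i\xi\cdot x}$. The normalizing integral is at least $\cos(1)\operatorname{vol}A_\xi$. By (7.1) and (7.2), both $q(\psi_\xi)$ and every continuous seminorm of $\psi_\xi$ grow at most polynomially in $\xi$.

We prove by descending induction on $k$ that $q(\psi)<\infty$ whenever $\psi$ lies in $W_k$ near $Z$. For $k=n+1$ this is trivial. In general, $\sigma_k\psi$ agrees near $Z$ with a smooth periodic function
$$\sum_\xi e^{i\xi\cdot x}v_\xi ,$$
where $\xi$ runs over a lattice and the coefficients $v_\xi\in\mathrm{Val}_k^\infty$ decrease rapidly. The series $\psi'=\sum\psi_\xi\cdot v_\xi$ converges in $\mathcal V^\infty(\mathbb R^n)$, and
$$q(\psi')\le\sum q(\psi_\xi)\,q(v_\xi)<\infty .$$
By (V1), $\psi-\psi'$ lies in $W_{k+1}$ near $Z$. This completes the induction. ∎

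*Proof of Theorem C.* By Lemma 7.1 and (5.2), multiplication by a smooth valuation is continuous for the topology of $CV(M)$. By Theorem B it extends uniquely to $CV(M)$, and the module identities pass to the limit.

Given a compact set, (5.1) with $\nu=\chi$ yields smooth valuations $\chi_i$, supported in the interiors of small balls $Z_i$, whose sum is $\chi$ near that set. For $\psi$ supported in that set and smooth $\phi$,
$$\Big|\int_M\psi\cdot\phi\Big|=\Big|\sum_i(\chi_i\cdot\psi\cdot\phi)(Z_i)\Big|\le\sum_iq_i(\chi_i\cdot\psi)\,\|\phi\|_{Z_i},$$
where $q_i$ is the seminorm associated with $Z_i$. Since the $q_i$ are continuous, Theorem B gives a unique continuous extension $CV(M)\to\mathcal V^{-\infty}(M)$.

Suppose $\mu$ lies in its kernel. Let $P$ be a smooth body in a chart, and let $\kappa$ be supported near the identity. By (V2),
$$\int_M\psi_{P,\kappa}\cdot\phi=\int\phi(gP)\,d\kappa(g)$$
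for smooth $\phi$. Letting $\phi\to\mu$ gives $\int\mu(gP)\,d\kappa(g)=0$. As $\kappa$ tends to the point mass at the identity, we obtain $\mu(P)=0$. Corollary 4.2 shows that $\mu=0$. ∎

## References

[A1] S. Alesker, Continuous rotation invariant valuations on convex sets, *Ann. of Math.* 149 (1999).

[A2] S. Alesker, On P. McMullen's conjecture on translation invariant valuations, *Adv. Math.* 155 (2000).

[A3] S. Alesker, Description of translation invariant valuations on convex sets with solution of P. McMullen's conjecture, *Geom. Funct. Anal.* 11 (2001).

[A4] S. Alesker, The multiplicative structure on continuous polynomial valuations, *Geom. Funct. Anal.* 14 (2004).

[A5] S. Alesker, Theory of valuations on manifolds: I, *Israel J. Math.* 156 (2006); II, *Adv. Math.* 207 (2006); IV, *Lecture Notes in Math.* 1910 (2007).

[AF] S. Alesker and J. H. G. Fu, Theory of valuations on manifolds III, *Trans. Amer. Math. Soc.* 360 (2008).

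[BCO] J. M. Ball, J. C. Currie and P. J. Olver, Null Lagrangians, weak continuity, and variational problems of arbitrary order, *J. Funct. Anal.* 41 (1981).

[BDLR] C. Brouder, N. V. Dang, C. Laurent-Gengoux and K. Rejzner, Properties of field functionals and characterization of local functionals, arXiv:1705.01937.

[BFS] A. Bernig, J. H. G. Fu and G. Solanes, Integral geometry of complex space forms, *Geom. Funct. Anal.* 24 (2014).

[Bo] V. I. Bogachev, *Gaussian Measures*, Amer. Math. Soc., 1998.

[BV] A. Bernig and F. Voide, Spin-invariant valuations on the octonionic plane, *Israel J. Math.* 214 (2016).

[CG] J. Cheeger and D. Gromoll, On the structure of complete manifolds of nonnegative curvature, *Ann. of Math.* 96 (1972).

[F1] J. H. G. Fu, Algebraic integral geometry, arXiv:1103.6256.

[F2] J. H. G. Fu, Intersection theory and the Alesker product, *Indiana Univ. Math. J.* 65 (2016); arXiv:1408.4106.

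[Fe] H. Federer, Curvature measures, *Trans. Amer. Math. Soc.* 93 (1959).

[Fm] Fu, Monotone Hadwiger theorems on spherical and hyperbolic convex sets, arXiv:2609.07105.

[Gr] L. Gross, Potential theory on Hilbert space, *J. Funct. Anal.* 1 (1967).

[GW] R. E. Greene and H. Wu, $C^\infty$ convex functions and manifolds of positive curvature, *Acta Math.* 137 (1976).

[Ha] H. Hadwiger, *Vorlesungen über Inhalt, Oberfläche und Isoperimetrie*, Springer, 1957.

[K1] J. Knoerr, Smooth valuations on convex bodies and finite linear combinations of mixed volumes, arXiv:2312.08183.

[K2] J. Knoerr, Isometry invariant valuations on spherical polytopes, arXiv:2608.26015.

[K3] J. Knoerr, Hadwiger's Theorem on hyperbolic space, arXiv:2609.29716.

[K4] J. Knoerr, Integral representation of polynomial local functionals on convex functions, arXiv:2604.24485.

[Kl] D. A. Klain, Isometry-invariant valuations on hyperbolic space, *Discrete Comput. Geom.* 36 (2006).

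[KR] D. A. Klain and G.-C. Rota, *Introduction to Geometric Probability*, Cambridge Univ. Press, 1997.

[L1] M. Lotz, Monotone invariant valuations on convex cones, arXiv:2609.09335.

[L2] M. Lotz, Hadwiger's classification theorem on the sphere via signed orthoscheme decompositions, arXiv:2609.17437.

[Pe] A. Petrunin, Semiconcave functions in Alexandrov's geometry, *Surveys in Differential Geometry* XI (2007).

[RZ] J. Rataj and M. Zähle, *Curvature Measures of Singular Sets*, Springer, 2019.

[SW] G. Solanes and T. Wannerer, Integral geometry of exceptional spheres, arXiv:1708.05861.

[WW] S. Wang and S. Wu, The Spherical Hadwiger Theorem, arXiv:2608.27305.
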